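\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}

\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\NH}{NH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\aK}{\mathcal{K}}
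\newcommand{\aL}{\mathcal{L}}
\newcommand{\aN}{\mathcal{N}}
\newcommand{\aP}{\mathcal{P}}
\newcommand{\aX}{\mathcal{X}}
\newcommand{\aY}{\mathcal{Y}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bla}{\underline{\lambda}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tB}{\widetilde{\mathfrak{B}}}
\newcommand{\Lot}{\otimes^{\mathrm{L}}}
\newcommand{\conj}[1]{\quad\textnormal{ #1 }\quad}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theoremun}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}[subsection]{Definition}
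\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Quantum Link Homologies over the Sphere]{Categorified Quantum Groups and Link Homologies over the Sphere Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Steenrod algebra acts on categorified quantum groups because they are the
homology of towers of ring spectra. We show that the complexes from which
Webster builds his link homologies lift uniquely to modules over these towers.
This gives stable homotopy refinements of the link homologies attached to the
minuscule representations of every simple Lie algebra and, away from finitely
many primes, to all representations of every simply laced one.
\end{abstract}

\maketitle

\section{Introduction}\label{introsec}

A simple Lie algebra $\g$ determines a polynomial invariant of links whose
components are labelled by representations of $\g$. Using the categorified
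quantum groups of Khovanov, Lauda and Rouquier \cite{KL,Rou}, Webster realized
each of these polynomials as the Euler characteristic of a bigraded link
homology $\aK^{i,j}(\aL)$, see \cite{W1}.

For $\mathfrak{sl}(2)$ one can go further. Lipshitz and Sarkar showed that
Khovanov homology is the cohomology of a spectrum \cite{LS}. Beliakova and
Cooper found an action of the Steenrod algebra on the nilHecke algebras, and
they expected it to pass to the knot homologies built from categorified
quantum groups \cite{BC}. Together these results suggest that all of Webster's
invariants should come from stable homotopy theory.

The aim of this paper is to construct such refinements. Our invariants are
\emph{synthetic spectra}, in the sense of \cite{Pst,GIKR}. A synthetic spectrum
has bigraded homology and an underlying ordinary spectrum. After completion at
a prime it is the same thing as a cellular motivic spectrum over $\CC$.

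\begin{theoremun}
Let $\g$ be any simple Lie algebra and let $\aL$ be an oriented link labelled
by minuscule representations. There is a finite synthetic spectrum $X(\aL)$,
whose homotopy type is an invariant of $\aL$, such that
$$H^{i,j}(X(\aL);k)\cong \aK^{i,j}(\aL;k)$$
for every field $k$. The underlying spectrum $\aX(\aL)$ is finite and there is
a spectral sequence $\aK^{i,j}(\aL;k)\Rightarrow H_{-i-j}(\aX(\aL);k)$. It
collapses when $\g$ is simply laced and $k=\QQ$.
\end{theoremun}

Besides the exterior powers in type $A$, this covers the spin representations,
the vector representations of $\mathfrak{sp}(2n)$ and $\mathfrak{so}(2n)$, and
the representations $\mathbf{27}$ of $E_6$ and $\mathbf{56}$ of $E_7$. The
second theorem allows arbitrary labels and includes $E_8$.

\begin{theoremun}
Let $\g$ be simply laced and fix a finite set of irreducible representations.
There is an integer $N\geq 1$ such that every oriented link $\aL$ with labels
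in this set has an invariant $X(\aL)$, a bounded below synthetic spectrum with
$N$ inverted, whose homology is $\aK(\aL;k)$ whenever $N\ne 0$ in $k$.
\end{theoremun}

The integer $N$ does not depend on the link.

The construction has two ingredients. First, Lusztig's sheaves on spaces of
quiver representations can be taken with coefficients in the sphere spectrum.
Their endomorphisms lift Webster's algebras, and for $\mathfrak{sl}(2)$ they
induce the Steenrod structure of \cite{BC}. Second, the complex of a tangle with
no local maxima has no self-extensions of positive total degree $i+j$. Such a
complex lifts to the sphere in exactly one way. We cut a link along a bridge
sphere, lift the two halves, and take the spectrum of maps between them. No
coherent cube of resolutions is needed.

We know of no earlier refinement outside of type $A$. Other constructions for
$\mathfrak{sl}(2)$ are in \cite{HKK,LLS,LOS}. For $\mathfrak{sl}(n)$, Jones,
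Lobb and Sch\"utz treat matched diagrams \cite{JLS}, and Kitchloo builds
filtered equivariant spectra from Bott--Samelson varieties \cite{Kit}. Closest
to this paper is the work of Hu, Kriz and Somberg \cite{HKS}, who lift a
representation theoretic construction of $\mathfrak{sl}(n)$ homology at large
primes. A program for lifting categorified quantum groups to spectra was
begun in \cite{DGLM}. Related actions of the Witt algebra are studied in
\cite{KR,GL,GR}.

Some things are not proved here. The spectrum $\aX(\aL)$ does not come with a
splitting by quantum degree, and we do not claim that the spectral sequence
collapses in positive characteristic. We do not compare $\aX(\aL)$ with the
spectrum of \cite{LS}. The Lie algebras $F_4$ and $G_2$ have no minuscule
representations and are covered by neither theorem.

The paper is arranged as follows. Section \ref{synsec} reviews synthetic
spectra and states the lifting theorem. Section \ref{klrwsec} recalls Webster's
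algebras and lifts them to ring spectra. Section \ref{tanglesec} studies the
complexes of trivial tangles. The link invariants are constructed in Section
\ref{linksec}, and Section \ref{steensec} relates them to the Steenrod algebra.
The longer arguments are collected in Section \ref{proofsec}.

\section{Synthetic Spectra}\label{synsec}

In this section we recall the filtered model of even $MU$-synthetic spectra.
Details can be found in \cite{GIKR,Pst} and Appendix C of \cite{BHS}.

Fix a subring $R\subset\QQ$. For a spectrum $E$ and an integer $w$, called the
\emph{weight}, set
$$\Gamma(E)_w = \Tot\,\big(E\otimes MU^{\otimes \bullet+1}\big)_{\geq 2w}.$$
The subscript on the right denotes a connective cover, and we localize the
result at $R$. The functor $\Gamma(-)$ is lax symmetric monoidal, so
$\Gamma=\Gamma(\Sph)$ is a graded $E_\infty$ ring. The maps
$\Gamma_{w}\to\Gamma_{w-1}$ are multiplication by an element $\tau$ of weight
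$-1$. A \emph{synthetic spectrum} is a graded $\Gamma$ module. It is
\emph{finite} when it is a perfect module. Connectivity always refers to
homotopy degree, uniformly in the weight.

We use two properties, both of which follow from the Adams--Novikov spectral
sequence.
\begin{enumerate}
\item The ring $\Gamma$ is connective, $\pi_0\Gamma=R[\tau]$, and each
$\pi_n\Gamma$ is a finitely generated $R[\tau]$ module. Inverting $\tau$ gives
$\Sph_R[\tau^{\pm1}]$.
\item On finite spectra $E$ with only even cells, $\Gamma(-)$ is monoidal and
takes finite values. The module $R\otimes_\Gamma\Gamma(E)$ consists of the
groups $H_{2w}(E;R)$, placed in degree $2w$ and weight $w$.
\end{enumerate}

\begin{definition}
The \emph{reduction} of a synthetic spectrum $X$ is
$\overline X=R\otimes_\Gamma X$. Its \emph{homology} and its \emph{underlying
spectrum} are
$$H^{i,j}(X;k)=\pi_{-i-j}(k\otimes_\Gamma X)_{-j/2}\conj{and} X[\tau^{-1}]_0 .$$
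We call $X$ \emph{complete} when it is bounded below and
$R[\tau]\otimes_\Gamma X$ is $\tau$-complete.
\end{definition}

Finite synthetic spectra are complete, because $\tau$ has non-zero weight.

\begin{lemma}\label{naklemma}
Let $X$ be complete. If $\overline X$ is $c$-connective then so is $X$. If
$\overline X$ is perfect then $X$ is finite. In particular, a map of complete
modules is an equivalence when its reduction is.
\end{lemma}
\begin{proof}
The module $R[\tau]\otimes_\Gamma X$ is the limit of a tower whose layers are
weight shifts of $\overline X$. So it is $c$-connective, or perfect, when
$\overline X$ is. For bounded below modules both properties are detected by
base change to $\pi_0\Gamma$, see \cite[\S2.7]{SAG}.
\end{proof}

\subsection{Spectral Models}\label{modelsec}

Our rings may have finitely many objects, that is, a fixed set of orthogonal
idempotents, and homomorphisms are functors. Modules are right modules. Let $S$
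be a Noetherian ring, graded by even integers.

\begin{definition}
A \emph{spectral model} of $S$ is a tower $\cdots\to\bS_{M+1}\to\bS_M\to\cdots$
of $E_1$ ring spectra, each finite with only even cells, together with an
isomorphism of towers
$$H_{-*}(\bS_M;\ZZ)\cong S/J_M .$$
Here $J_M$ is generated by a regular sequence of homogeneous central elements,
the least of whose degrees tends to infinity with $M$.
\end{definition}

By property (2), the reduction of $\Gamma(\bS_M)$ is the ring $R\otimes S/J_M$
with its part of degree $j$ placed in homotopy degree $-j$ and weight $-j/2$.
After regrading, its modules are complexes of evenly graded $R\otimes S/J_M$
modules. This identification is natural in the model.

\begin{notation}
From now on $S$ stands for $R\otimes S$. The group $\Ext^{i,j}(A,B)$ consists of
maps of cohomological degree $i$ which raise the internal degree by $j$. It
corresponds to homotopy degree $-i-j$ and weight $-j/2$. The shift $\{d\}$
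raises internal degrees by $d$.
\end{notation}

\begin{definition}
A \emph{finite complex} is a bounded complex of graded $S$ modules which are
finitely generated over $R$. A pair $(A,B)$ of finite complexes is
\emph{bounded} when there is an integer $c$ such that
$$\Ext_S^{i,j}(A,B)=0\conj{for} i+j>c.$$
It is \emph{non-positive} when one can take $c=0$. The complex $A$ is
non-positive when $(A,A)$ is.
\end{definition}

A \emph{lift} of an evenly graded finite complex $A$ is a $\Gamma(\bS_M)$ module
$Y$, for some $M$, which is finite over $\Gamma$, together with an isomorphism
$\overline Y\cong A$ in the derived category of $S$. We identify $Y$ with its
restrictions to all larger $M$, and define a synthetic spectrum
$$\Map(Y,Y')=\colim_M\ \map_{\Gamma(\bS_M)}(Y,Y').$$

\begin{theorem}\label{liftthm}
Let $A$ and $B$ be evenly graded finite complexes over a ring with a spectral
model.
\begin{enumerate}
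\item If $(A,B)$ is bounded and $Y$, $Y'$ are lifts, then $\Map(Y,Y')$ is
complete and its reduction is $\RHom_S(A,B)$.
\item If in addition $(A,B)$ is non-positive, then every morphism $A\to B$ is
the reduction of a map $Y\to Y'$.
\item If $A$ is non-positive then it has a lift, unique up to equivalence.
\end{enumerate}
\end{theorem}

This is an application of the usual obstruction theory for modules. The proof
is in Section \ref{liftproof}.

\section{KLRW Algebras}\label{klrwsec}

In this section we recall the algebras of Khovanov, Lauda, Rouquier and Webster
and construct spectral models for them. Let $\g$ be a simple Lie algebra other
than $G_2$, with simple roots $\alpha_i$. Write
$\langle\alpha_i,\alpha_i\rangle=2d_i$, where $d_i\in\{1,2\}$ and $d_i=1$ for
all $i$ if $\g$ is simply laced. Set $\lambda^i=\alpha_i^\vee(\lambda)$ and
$\lambda^*=-w_0\lambda$.

\subsection{Algebraic Formulation}\label{algsec}

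A \emph{word} $\bi$ is a finite sequence of black letters, which are vertices
$i$ of the Dynkin diagram, and red letters, which are dominant weights. Its
\emph{type} $(\bv,\bla)$ consists of the sum $\bv=\sum v_i\alpha_i$ of the black
letters and the sequence $\bla$ of red letters. Its weight is
$\wt=\sum\lambda_r-\bv$. We write $n=\sum v_i$.

The ring $\tT=\tT^{\bla}_{\bv}$ of \cite[\S4]{W1} has an idempotent $e_\bi$ for
each word of type $(\bv,\bla)$. It is spanned by diagrams of red and black
strands, in which black strands carry dots and red strands do not cross each
other. It acts on $\bigoplus_\bi\aP$, where $\aP$ is the polynomial ring with a
variable $x_a$ of degree $2d_i$ for each black letter $a$ of color $i$. Up to
sign, the action is as follows.
\begin{enumerate}
\item A dot on $a$ acts by $x_a$.
\item A crossing of equal black letters acts by a divided difference operator.
\item Any other crossing of letters $a$ and $b$ acts by $1$ in one direction
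and by a polynomial $Q_{ab}$ in the other.
\end{enumerate}
If $a$ has color $i$ and $b$ is the red letter $\lambda$ then
$Q_{ab}=x_a^{\lambda^i}$. For black letters of adjacent colors, $Q_{ab}$ is
$\pm(x_a-x_b)$ when the roots have equal length and $\pm(x_a^2-x_b)$ when $a$ is
short and $b$ is long. Otherwise $Q_{ab}=1$. The subring $\Sym\subset\aP$ of
polynomials which are symmetric in each color is central.

If $\bla'$ is obtained from $\bla$ by exchanging two neighbors then there is a
bimodule $\tB$ over $\tT$ and $\tT'=\tT^{\bla'}_\bv$. It is spanned by diagrams
in which these two red strands cross once \cite[\S6]{W1}, and the red crossing
acts on $\aP$ by $1$. For each admissible matching of two words choose a
diagram with the least number of crossings. For any such choice, these
diagrams times monomials in the dots span $\tT$ and $\tB$, and rewriting a
diagram in this form never adds crossings.

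Placing diagrams side by side defines homomorphisms
\begin{equation}\label{halleq}
\tT^{\bla_1}_{\bv_1}\otimes\tT^{\bla_2}_{\bv_2}\to\tT^{\bla_1\bla_2}_{\bv_1+\bv_2}.
\end{equation}
We write $\Res$ for restriction and $U\circ U'$ for the module induced from
$U\boxtimes U'$. Induction is exact. As a group, $U\circ U'$ is the sum of one
copy of $Ue_\bi\otimes U'e_{\bi'}$ for each shuffle of $\bi$ and $\bi'$ which
preserves the order of the red letters. When there are no red letters, these
rings and homomorphisms form the categorification $\mathcal U^+$ of half of
the quantum group.

A word is \emph{violating} when it begins with a black letter. Webster's
algebra $T$ and bimodule $\fB$ are the quotients of $\tT$ and $\tB$ by the
diagrams which factor through a violating word.

\begin{remark}
Grade a diagram by its degree as an operator on $\aP$. This grading is even.
It differs from Webster's by a shift of each module $e_\bi\tT$, so the two
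categories of graded modules are the same. Spectral models refer to the even
grading, and explicit degrees of diagrams refer to Webster's.
\end{remark}

\subsection{Geometric Formulation}\label{geosec}

Set $\DD_i=\CC$ if $d_i=1$ and $\DD_i=\HH$ if $d_i=2$. Let $V_i$ be the
tautological bundles on
$$\Gr_M=\prod_i\Gr(v_i,\DD_i^M).$$
Attach the space $\bigoplus_i\DD_i^{\lambda^i}$ to each red letter $\lambda$,
and let $W=\bigoplus_i W_i$ be the sum of these spaces. Orient the Dynkin
diagram and let $\aN_M$ be the total space of the bundle
$$N=\bigoplus_{i\to j}\Hom_{\DD_i\cap\DD_j}(V_i,V_j)\ \oplus\
\bigoplus_i\Hom_{\DD_i}(V_i,W_i).$$

Let $\Fl_M\to\Gr_M$ be the bundle of complete flags in the $V_i$. By taking
orthogonal complements, a point of $\Fl_M$ assigns a line to each black letter
of a word $\bi$, from left to right. Let $N_\bi\subset N$ consist of the maps
which send each of these lines into the sum of the spaces of the letters to its
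left. The total space $\aN_\bi$ of $N_\bi$ over $\Fl_M$ has a proper map
$\pi_\bi:\aN_\bi\to\aN_M$.

\begin{definition}
In the category of sheaves of spectra on $\aN_M$, set
$$\aY_\bi=(\pi_\bi)_*\Sph\conj{and}\bT_M=\End\Big(\bigoplus_\bi\aY_\bi\Big).$$
\end{definition}

\begin{theorem}\label{modelthm}
The tower $\bT_M$ is a spectral model of $\tT$. The homomorphisms
\eqref{halleq} come from maps of spectral models. The triangular ring
\begin{equation}\label{trieq}
\widehat T=\begin{pmatrix}\tT&\tB\\0&\tT'\end{pmatrix}
\end{equation}
has a spectral model whose diagonal entries are $\bT_M$ and $\bT'_M$.
\end{theorem}

For simply laced $\g$ and ordinary coefficients, the sheaves are Lusztig's
\cite{Lus} and their $\Ext$ algebra was computed in \cite{VV,W2}. The
quaternionic vertices are those of the real species of \cite{DR}. Section
\ref{modelproof} contains a proof, following the method of \cite{VV}.

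\section{The Complexes of Trivial Tangles}\label{tanglesec}

In this section we recall Webster's tangle functors and show that Theorem
\ref{liftthm} applies to them. Tangles are oriented and labelled by dominant
weights. An endpoint gives the red letter $\lambda$ or $\lambda^*$ according to
its orientation.

\begin{theorem}[{\cite[\S\S4--8]{W1}}]\label{websterthm}
Take coefficients in a field $k$.
\begin{enumerate}
\item The algebra $T$ and the bimodule $\fB$ are finite dimensional. The
functor $\BB=-\Lot_T\fB$ is an equivalence. On either side $\fB$ has a standard
filtration, so its projective dimension is bounded independently of $k$.
\item In type $(\lambda+\lambda^*,(\lambda,\lambda^*))$ there is, up to shift,
one simple $T$ module $L_\lambda$ which is killed by every word ending in a
black letter. It is absolutely simple.
\item The graded dimensions of $T$, $\fB$ and $L_\lambda$ are computed by the
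quantum group, and so do not depend on $k$.
\item Tangles act by functors between the derived categories of the algebras
$T$. A positive braid generator acts by $\BB$. A cup at the far right acts by
$K=-\circ L_\lambda$ and the corresponding cap acts by its right adjoint.
Isotopic tangles act by isomorphic functors, up to a shift which depends only
on the diagrams.
\item If all red letters are minuscule then $T$ is quasi-hereditary. Its
standard modules are the products $P_1\circ\cdots\circ P_\ell$ of
indecomposable projective modules over the algebras $T^{\lambda_r}$.
\end{enumerate}
\end{theorem}

In (4) we use the form of the theory in which cups are tensor products and caps
are their right adjoints. Linear duality $\star$, together with the mirror
image, exchanges it with the form in which caps are tensor products.

By (3), the integral forms of $T$ and $\fB$ are free of finite rank, and any
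graded lattice in the rational module $L_\lambda$ reduces to $L_\lambda$ over
every field. So $\BB$ and $K$ are defined over $R$, preserve finite complexes
and commute with base change. By the \emph{fibers} of a complex we mean its base
changes to $\QQ$ and to the fields $R/p$.

The next proposition allows us to pass between $T$ and $\tT$. With one red
letter, the sequence in (1) is due to Kang and Kashiwara \cite{KK}. Let
$\theta_i=R[x]$ be the free module over the ring of one black strand of color
$i$, and let $F_iU$ be the largest quotient of $U\circ\theta_i$ which is a $T$
module.

\begin{proposition}\label{resprop}
Let $U$ and $U'$ be modules over algebras $T$ with at least one red letter,
free of finite rank over $R$. The following hold over $R$ and over any field.
\begin{enumerate}
\item With $d=\langle\alpha_i,\wt U\rangle$, there is an exact sequence
$$0\to\theta_i\circ U\{d\}\to U\circ\theta_i\to F_iU\to0.$$
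\item The $\tT$ module $T$ has a finite projective resolution, and the functor
$D(T)\to D(\tT)$ is fully faithful.
\item $T\Lot_{\tT}\tB\cong\fB$.
\item $U\circ U'$ is a $T$ module and the unit
$U\boxtimes U'\to\Res(U\circ U')$ is an isomorphism.
\end{enumerate}
\end{proposition}

For a proof, see Section \ref{resproof}.

\subsection{Non-positivity}

\begin{definition}
The ring $R$ is \emph{admissible} for $\lambda$ when
\begin{enumerate}
\item in every fiber, $\Ext^{i,j}(L_\lambda,L_\lambda)=0$ for $i+j>0$,
\item over $R$, the module $L_\lambda$ has a resolution by finitely generated
projective $T$ modules whose $i$th term is generated in degrees at least $i-c$,
for some constant $c$,
\end{enumerate}
and the same is true for $\lambda^*$.
\end{definition}

\begin{proposition}\label{admprop}
If $\lambda$ is minuscule then $\ZZ$ is admissible, and the resolution can be
taken to be finite. If $\g$ is simply laced and $\lambda$ is arbitrary then
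$\ZZ[1/N]$ is admissible for some $N$.
\end{proposition}

For a proof, see Section \ref{admproof}. From now on $R$ is admissible for
every label in use.

A \emph{trivial tangle} is a braid applied to a row of unnested cups. A full
twist does not change the isotopy class of a row of cups, so the braid may be
taken to be positive. We define the complex of a trivial tangle $a$ by applying
the corresponding functors $\BB$ to the module
$$C=L_{\lambda_1}\circ\cdots\circ L_{\lambda_m}.$$
The result is a finite complex $A(a)$ over $R$.

\begin{proposition}\label{tangleprop}
Let $a$ and $b$ be trivial tangles with the same endpoints.
\begin{enumerate}
\item The complex $A(a)$ and its fibers are non-positive. The part of
$\RHom(A(a),A(a))$ of internal degree zero is $R$.
\item Up to shift, $A(a)$ depends only on the isotopy class of $a$.
\item The pair $(A(a),A(b))$ is bounded. If the labels are minuscule then
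$\Ext(A(a),A(b))$ is finitely generated over $R$.
\end{enumerate}
\end{proposition}
\begin{proof}
In each internal degree, $\RHom$ between finite complexes has finitely
generated cohomology groups and commutes with passage to the fibers. So
vanishing can be checked on the fibers, as can the invertibility of a map.

Since $\BB$ is an equivalence, Proposition \ref{resprop} shows that in each
fiber
$$\Ext(A(a),A(a))\cong\Ext(C,C)\cong\bigotimes_r\Ext(L_{\lambda_r},L_{\lambda_r}).$$
Each factor lies in the region $0\leq i\leq-j$ and is one dimensional when
$j=0$. This proves (1).

Two presentations of $a$ give complexes $A$ and $A'$ which, after a shift, have
isomorphic fibers. By (1), the part of $\RHom(A,A')$ of internal degree zero
has fibers $k$, so it is free of rank one. A generator is an isomorphism in
every fiber. This proves (2).

By adjunction $\RHom(A(a),A(b))=\RHom(C,B')$, where $B'$ is obtained from $A(b)$
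by functors $\RHom(\fB,-)$. The complex $B'$ is finite, because $\fB$ has finite
projective dimension. By Proposition \ref{resprop}(2), each $L_{\lambda_r}$ has
a projective resolution over $\tT$ whose $i$th term is generated in degrees at
least $i-c'$. Induction is exact and preserves projectives, so $C$ has one too.
It is finite when the labels are minuscule. This proves (3).
\end{proof}

By (1) the complex $A(a)$ is indecomposable, so we may shift it into even
internal degrees.

\section{Stable Homotopy Types of Links}\label{linksec}

In this section we define the invariants and prove the theorems stated in the
introduction.

Let $\bar a$ be the reflection of a trivial tangle $a$, with its orientation
reversed. A \emph{bridge presentation} of a link $\aL$ is a pair $(a,b)$ of
trivial tangles with $\aL=\bar a\, b$. The functor of $\bar a$ is right adjoint
to the functor of $a$, so Webster's homology is
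\begin{equation}\label{homologyeq}
\aK(\aL;k)=\Ext\big(A(a)\Lot k,\,A(b)\Lot k\big).
\end{equation}
We suppress the overall shift of bidegree which normalizes this group and
records the framing. The same convention applies to the spectra below.

\begin{definition}
Let $Y_a$ and $Y_b$ be the lifts of $A(a)$ and $A(b)$ over the model $\bT_M$.
They exist and are unique by Theorem \ref{liftthm} and Proposition
\ref{tangleprop}. Set
$$X(a,b)=\Map(Y_a,Y_b).$$
\end{definition}

\begin{theorem}\label{mainthm}
The synthetic spectrum $X(\aL)=X(a,b)$ depends only on the labelled oriented
link $\aL$, up to equivalence. It is complete, and its homology is $\aK(\aL;k)$
for every field $k$ over $R$. It is finite when the labels are minuscule.
\end{theorem}
\begin{proof}
The last two sentences follow from Theorem \ref{liftthm}(1), Proposition
\ref{tangleprop}(3) and Lemma \ref{naklemma}.

By Birman's theorem on plats \cite{Bir}, two bridge presentations of a link are
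related by the following moves and their inverses.
\begin{enumerate}
\item Change $a$ or $b$ by an isotopy which fixes the endpoints.
\item Replace $(a,b)$ by $(\sigma a,\sigma b)$, where $\sigma$ is a positive
braid generator.
\item Replace $(a,b)$ by $(a^+,z)$. Here $a^+$ is $a$ with a cup added at the far
right, and $z$ is a trivial tangle which becomes isotopic to $b$ when its last
two endpoints are capped off.
\end{enumerate}
The first two account for Birman's double cosets and the third for her
stabilization. The moves are read off from an isotopy of the link, so they
respect orientations and labels.

Write $A=A(a)$ and $B=A(b)$. Move (1) does not change these complexes, and so it
does not change their lifts.

For move (2), induce $A$ and $B$ from $\tT$ to the triangular ring
\eqref{trieq}. By Proposition \ref{resprop}(3), the results are the finite
complexes $\widehat A=(A,\BB A)$ and $\widehat B=(B,\BB B)$. Restriction to the
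two diagonal entries gives maps
\begin{equation}\label{braideq}
\RHom_{\tT}(A,B)\longleftarrow\RHom_{\widehat T}(\widehat A,\widehat B)
\longrightarrow\RHom_{\tT'}(\BB A,\BB B).
\end{equation}
The first is an isomorphism by adjunction. The second is then the map induced
by the equivalence $\BB$, so it is an isomorphism too. In the same way
$\widehat A$ and $\widehat B$ are non-positive, so they have lifts
$\widehat Y_a$ and $\widehat Y_b$. By uniqueness these restrict to the lifts of
$A$, $B$, $\BB A$ and $\BB B$. We obtain maps of complete modules
$$X(a,b)\longleftarrow\Map(\widehat Y_a,\widehat Y_b)\longrightarrow
X(\sigma a,\sigma b)$$
which reduce to \eqref{braideq}. They are equivalences by Lemma
\ref{naklemma}.

For move (3), write $Z=A(z)$ and $A(a^+)=KA=A\circ L$. After a shift, the right
adjoint of $K$ sends $Z$ to $B$ in every fiber. So in every fiber
$$\RHom(KB,Z)\cong\RHom(B,B).$$
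It follows that the pair $(KB,Z)$ is non-positive and that the part of
$\RHom(KB,Z)$ of internal degree zero is free of rank one. Let $v:KB\to Z$ be a
generator. In every fiber $v$ is adjoint to an isomorphism, so the composite
\begin{equation}\label{stabeq}
\RHom(A,B)\xrightarrow{\ K\ }\RHom(KA,KB)\xrightarrow{\ v\ }\RHom(KA,Z)
\end{equation}
is an isomorphism.

Now work over the source of \eqref{halleq}. Let $Y_L$ be the lift of $L$. By
Theorem \ref{modelthm}, the functor $\Res$ is defined on lifts. The pair
$(B\boxtimes L,\Res Z)$ is non-positive by adjunction, so the adjoint of $v$
lifts to a map $Y_b\otimes Y_L\to\Res Y_z$. Likewise the isomorphism of
Proposition \ref{resprop}(4) lifts to an equivalence
$Y_a\otimes Y_L\simeq\Res Y_{a^+}$. Together they define maps
$$X(a,b)\longrightarrow\Map(Y_a\otimes Y_L,\Res Y_z)\longleftarrow X(a^+,z).$$
All three modules are complete. The right map reduces to the adjunction
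isomorphism. Under that isomorphism the left map reduces to \eqref{stabeq}.
Both are equivalences by Lemma \ref{naklemma}.
\end{proof}

\subsection{The Underlying Spectrum}

Suppose that the labels are minuscule and $R=\ZZ$. The underlying spectrum
$\aX(\aL)$ of $X(\aL)$ is then a finite spectrum and an invariant of $\aL$.

\begin{corollary}\label{sscor}
For every field $k$ there is a spectral sequence
$$\aK^{i,j}(\aL;k)\Rightarrow H_{-i-j}(\aX(\aL);k)$$
whose pages are link invariants. The differential $d_r$, $r\geq1$, has bidegree
$(2r+1,-2r)$. If $\g$ is simply laced and $k=\QQ$ then every $d_r$ is zero.
\end{corollary}
\begin{proof}
This is the $\tau$-Bockstein spectral sequence of the perfect module
$k[\tau]\otimes_\Gamma X(\aL)$.

If $\g$ is simply laced then the maps $\pi_\bi$ are algebraic and defined over
$\ZZ$. By Section \ref{modelproof}, the homology of $\bT_M$ is spanned by
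algebraic cycles, so it is pure. Purity implies that $\QQ\otimes\bT_M$ is formal,
by Deligne's argument, see the appendices of \cite{PVdB}. Take $R=\QQ$, so that
$\Gamma=\QQ[\tau]$. Formality gives $\Gamma(\bT_M)\simeq\QQ[\tau]\otimes\tT/J_M$.
By uniqueness, $Y_a$ and $Y_b$ are obtained from their reductions by extension
of scalars. So $\tau$ acts injectively on the homotopy of
$\map_{\Gamma(\bT_M)}(Y_a,Y_b)$, and hence on that of the colimit.
\end{proof}

The two theorems in the introduction follow from Proposition \ref{admprop},
Theorem \ref{mainthm} and Corollary \ref{sscor}.

\begin{proposition}\label{kunnethprop}
For a split union of links with minuscule labels,
$$X(\aL\sqcup\aL')\simeq X(\aL)\otimes_\Gamma X(\aL').$$
\end{proposition}
\begin{proof}
Place bridge presentations $(a,b)$ and $(a',b')$ side by side. By Proposition
\ref{resprop}(4), the functor $\Res$ maps the left side to
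$\Map(Y_a\otimes Y_{a'},Y_b\otimes Y_{b'})$. The external product maps the right
side to the same module. Both maps reduce to isomorphisms.
\end{proof}

\section{Relation to Steenrod Structures}\label{steensec}

As in \cite{BC}, let $\aA_p$ be the algebra of reduced powers $P^n$, with
$P^n=\Sq^{2n}$ and the Bockstein set to zero when $p=2$.

The ring $\tT\otimes\FF_p$ is the limit of the rings $H_{-*}(\bT_M;\FF_p)$. It is
therefore an $\aA_p$ module algebra, and its action on
$\aP\otimes\FF_p=\lim_M H^*(\aN_\bi;\FF_p)$ satisfies the Cartan formula. Take
$\g=\mathfrak{sl}(2)$ and no red letters. In the limit $\pi_\bi$ is the map
$BU(1)^n\to BU(n)$, and
$$\tT=\NH_n=\End_{\Sym}(\aP).$$
The Cartan formula forces $\aA_p$ to act by conjugation. This is the standard
Steenrod structure of \cite[\S4]{BC}. The operations reach link homology through
the modules $Y_a$.

\begin{corollary}
If $p$ is not invertible in $R$ then $\aK(\aL;\FF_p)$ is an $\aA_p$ module, in
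which $P^n$ has bidegree $(0,2n(p-1))$. Its isomorphism class is a link
invariant.
\end{corollary}
\begin{proof}
Under the equivalence with $p$-complete cellular motivic spectra \cite{Pst},
the module $\FF_p[\tau]$ represents motivic cohomology. Voevodsky's reduced
powers \cite{Voe} act on it by $\Gamma$ linear maps, and modulo $\tau$ they
satisfy the relations of $\aA_p$. So $\aA_p$ acts on the homotopy of
$(\FF_p[\tau]/\tau)\otimes_\Gamma X(\aL)$.
\end{proof}

The following example, modelled on one in \cite{LLS}, shows that $\aX(\aL)$ is
not in general the wedge of Moore spectra determined by its homology.

\begin{example}
Take the standard representation of $\mathfrak{sl}(2)$. Over any field,
Webster's functors are given by Bar-Natan's complexes, with homological degree
$i+j$ and quantum degree $j$ \cite{W3}. Let $a$ be two adjacent cups, let $b$ be
two nested cups and let $\sigma$ cross the middle strands. Set
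$A_m=A(\sigma^ma)$ and $B=A(b)$. The pair $(a,\sigma^3a)$ presents a trefoil
$\aL$.

In every fiber there is a map between shifts of $A_{m-1}$ and $A_m$ whose cone
is a shift of $B$. It spans the homology of an unknot in one internal degree.
As in Proposition \ref{tangleprop}(2), the map and the identification of its
cone are therefore defined over $\ZZ$. So $\RHom(A_0,A_3)$ is a complex made of
$\Ext(A_0,A_0)$ and three copies of $\Ext(A_0,B)=\ZZ[x]/(x^2)$.

The map adjacent to $\Ext(A_0,A_0)$ has full rank in every fiber. The other two
are induced by linear elements of $\Ext(B,B)=\ZZ[x,y]/(x^2,y^2)$ whose
coefficients are non-zero in every fiber. These elements are $\pm x\pm y$, and
they act by $0$ or $\pm2x$. The homology of $\aL$ has dimension $4$ over $\QQ$ and
$6$ over $\FF_2$, so its torsion is $\ZZ/2$.

The trefoil is thin, so the spectral sequence collapses for degree reasons.
Hence $H_*(\aX(\aL);\ZZ)$ has torsion $\ZZ/2$ and there is a class $u$ with
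$\Sq^1u\neq0$. By Proposition \ref{kunnethprop} and the Cartan formula,
$\Sq^2(u\otimes u)\ne0$ on $\aX(\aL\sqcup\aL)$.
\end{example}

\section{Proofs}\label{proofsec}

This section supplies the four arguments which were postponed. Each uses the
notation of the section in which the statement appears.

\subsection{Proof of Theorem \ref{liftthm}}\label{liftproof}

We first work at a single level of the tower. Let $\Lambda$ be a $\Gamma$
algebra which is finite over $\Gamma$. Call a $\Lambda$ module finite when it
is finite over $\Gamma$.

\begin{lemma}\label{maplemma}
Let $Y$ and $Y'$ be finite $\Lambda$ modules such that
$\map_{\overline\Lambda}(\overline Y,\overline{Y'})$ is $c$-connective. Then
$X=\map_\Lambda(Y,Y')$ is complete and $c$-connective, its reduction is
$\map_{\overline\Lambda}(\overline Y,\overline{Y'})$, and
$\pi_cX\to\pi_c\overline X$ is onto.
\end{lemma}
\begin{proof}
For a $\Gamma$ module $U$ set $\Phi(U)=\map_\Lambda(Y,Y'\otimes_\Gamma U)$. The
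functor $\Phi$ preserves limits because $Y'$ is finite, and
$\Phi(R)=\map_{\overline\Lambda}(\overline Y,\overline{Y'})$.

As graded modules $R[\tau]=\lim R[\tau]/\tau^m$. So $\Phi(R[\tau])$ is
$\tau$-complete and $c$-connective. A finitely generated graded $R[\tau]$ module
$U$ has a finite free resolution, so $\Phi(U)$ is also $c$-connective. Using
Postnikov towers, $\Phi(U)$ is $(c+m)$-connective whenever $U$ is
$m$-connective with finitely generated homotopy groups. In particular
$X=\Phi(\Gamma)$ is $c$-connective.

The map $X\otimes_\Gamma U\to\Phi(U)$ is an equivalence for finite $U$. A bounded
below module with finitely generated homotopy groups receives maps from finite
modules with arbitrarily connective cofibers. So the map is an equivalence for
these modules too. Taking $U=R[\tau]$ and $U=R$ shows that $X$ is complete and
identifies $\overline X$. Finally $\pi_c\overline X=\pi_cX/\tau$.
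\end{proof}

\begin{lemma}\label{existlemma}
Let $A$ be a $\overline\Lambda$ module which is perfect over $R$. If
$\map_{\overline\Lambda}(A,A)$ is connective then $A$ is the reduction of a
finite $\Lambda$ module.
\end{lemma}
\begin{proof}
We pass from $R$ to $R[\tau]$ through the rings $R[\tau]/\tau^m$, and from
$R[\tau]$ to $\Gamma$ through the Postnikov tower. Each step is a square zero
extension with ideal $U[s]$, $s\geq0$. In the first tower $U$ is a weight shift
of $R$, and in the second it is the finitely generated $R[\tau]$ module
$\pi_s\Gamma$.

The obstruction to extending a module $Y$ across such a step lies in
$$\pi_{-s-2}\map(Y,Y\otimes U),$$
see \cite[\S16.2]{SAG}. In the first tower the mapping spectrum is connective
by assumption. In the second it is connective by the second paragraph of the
previous proof. So every obstruction vanishes.

For both towers, the monoidal category of perfect graded modules over the limit
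is the limit of the categories of perfect graded modules. The successive
extensions therefore assemble to a finite $\Lambda$ module.
\end{proof}

\begin{proof}[Proof of the theorem]
Let $f\in S$ be a central non-zero-divisor of degree $d\geq2$, and let $A$ and
$B$ be complexes over $S/f$ with bounded cohomology. The triangle
$A\{d\}[1]\to A\Lot_S S/f\to A$ gives an exact sequence
$$\Ext_{S/f}^{i-2,j+d}\to\Ext_{S/f}^{i,j}\to\Ext_S^{i,j}\to\Ext_{S/f}^{i-1,j+d}$$
for the pair $(A,B)$. Suppose that $\Ext_S$ vanishes for $i+j>c$. By induction
on $i$ so does $\Ext_{S/f}$. The middle map is then an isomorphism for
$i+j>c+2-d$. Apply this to each generator of $J_M$ in turn. For a bounded pair,
$\Ext_{S/J_M}$ vanishes for $i+j>c$, and it agrees with $\Ext_S$ in a range of
total degrees which grows without bound as $M$ increases.

By Lemma \ref{maplemma}, each $\map_{\Gamma(\bS_M)}(Y,Y')$ is complete with
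reduction $\RHom_{S/J_M}(\overline Y,\overline{Y'})$. By Lemma \ref{naklemma},
the connectivity of the transition maps tends to infinity. So the colimit is
complete and has reduction $\RHom_S(A,B)$. This proves (1).

In (2), a morphism $A\to B$ is defined over $S/J_M$ for large $M$, and it lifts
by the last assertion of Lemma \ref{maplemma}. In (3), the ideal $J_M$ kills $A$
for large $M$, and $A$ is non-positive over $S/J_M$. So Lemma \ref{existlemma}
gives a lift. Given two lifts, the identity of $A$ lifts to a map between them.
It is an equivalence by Lemma \ref{naklemma}.
\end{proof}

\subsection{Proof of Theorem \ref{modelthm}}\label{modelproof}

\begin{proof}
We use the six operations for sheaves of spectra \cite{Vol}. Let $\bi$ and $\bj$
be words with the same letters. We allow their red letters to differ by one
exchange, so as to treat $\tT$ and $\tB$ together. Set
$Z=\aN_\bi\times_{\aN_M}\aN_\bj$.

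By base change, $\map(\aY_\bj,\aY_\bi)$ is the Borel--Moore homology spectrum of
$Z$, twisted by the negative of the tangent bundle of $\aN_\bi$. Stratify $Z$ by
the relative position $w\in\prod_i\Sigma_{v_i}$ of the two flags. The stratum
$Z_w$ is a vector bundle, with fiber $N_\bi\cap N_\bj$, over a bundle of Schubert
cells over $\Fl_M$. All of these have even dimension. So $\map(\aY_\bj,\aY_\bi)$
has a finite filtration whose layers are the duals of Thom spectra of even
virtual bundles over $\Fl_M$. It is therefore finite with only even cells, and
its homology is the corresponding $\Ext$ group with integer coefficients.

Let $H$ be the limit of these groups over $M$. It is the equivariant
Borel--Moore homology of the fiber of $Z\to\Gr_M$, for the product $G$ of the
groups $U(v_i)$ and $Sp(v_i)$. Each stratum contributes a free $\aP$ module of
rank one. At level $M$ it contributes the quotient by the kernel of
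$\Sym\to H^*(\Gr_M)$. So the homology at level $M$ is $H/J_M$, where $J_M$ is
generated by the complete symmetric functions $h_{M-v_i+1},\ldots,h_M$ in each
color. They form a regular sequence because $H$ is free over $\Sym$.

It remains to identify $H$. It acts on $\lim_M H^*(\aN_\bi)=\aP$. A maximal torus
of $G$ fixes no non-zero vector of $N$, and it fixes only the coordinate flags.
By the localization formula, a class supported on the strata $u\leq w$ acts by
an operator $\sum_{u\leq w}c_uu$ with rational functions $c_u$. If the class
restricts to $g\cdot[Z_w]$ on $Z_w$ then $c_w=\pm g\,\epsilon_w$, where
$$\epsilon_w=\frac{\text{Euler class of }N_\bi/(N_\bi\cap N_\bj)}
{\text{Euler class of the Schubert cell}}\neq0 .$$
So the action is faithful, and any family of classes with leading terms
$\pm\epsilon_ww$ is a basis of $H$ over $\aP$.

If a line has torus weight $t_a$, set $x_a=t_a$ when it is complex and
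$x_a=t_a^2$ when it is quaternionic. The summand of $N$ which joins two letters
$a$ and $b$ then has Euler class $\pm Q_{ab}$. For instance, maps between a
complex line $a$ and a quaternionic line $b$ have Euler class
$\pm(t_a-t_b)(t_a+t_b)=\pm(x_a^2-x_b)$.

Suppose that $\bi$ and $\bj$ differ by exchanging two neighbors which are not
equal black letters. Then one of $N_\bi$ and $N_\bj$ contains the other, and the
restriction and Gysin maps act by $1$ and $\pm Q_{ab}$. If two neighbors in $\bi$
are equal black letters, then $\pi_\bi$ factors through a bundle with fiber
$\DD_iP^1$. Integration along this fiber is the divided difference operator, up
to sign. So $H$ contains the operator of every diagram.

Both $\epsilon_w$ and the leading coefficient of a minimal diagram for $w$ are
products over the pairs of letters whose order is reversed. In each product a
pair contributes the same factor $1$, $\pm Q_{ab}$ or $\pm(x_a-x_b)^{-1}$. The
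spanning set of Section \ref{algsec} therefore maps to a basis of $H$. Thus $H$
is $e_\bi\tT e_\bj$ or $e_\bi\tB e_\bj$, compatibly with composition. This gives
the models of $\tT$ and $\widehat T$.

For \eqref{halleq}, let $\aN_M$, $\aN'_M$ and $\aN''_M$ be the spaces for the two
factors and for the target. Let $\mathcal E$ consist of a point of $\aN''_M$ and
a subspace $V\subset V''$ of dimension $\bv_1$ which it maps into $V\oplus W$,
where $W$ belongs to the first factor. Identifying $V''/V$ with the orthogonal
complement of $V$ gives maps
$$\aN_M\times\aN'_M\xleftarrow{\ q\ }\mathcal E\xrightarrow{\ p\ }\aN''_M,$$
and $p$ is proper. By base change
$p_*q^*(\aY_\bi\boxtimes\aY_{\bi'})=\aY_{\bi\bi'}$, compatibly with restriction
from level $M+1$ to level $M$. This defines a map of towers
$\bT_M\otimes\bT'_M\to\bT''_M$. Pullback along $q$ is natural and identifies
$\aP\otimes\aP'$ with $\aP''$. So in homology the image of $f\otimes f'$ acts on
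$\aP''$ as $f\otimes f'$. By faithfulness, the map is \eqref{halleq}.
\end{proof}

\subsection{Proof of Proposition \ref{resprop}}\label{resproof}

\begin{proof}
Let $e$ be the sum of the violating idempotents. Every word which acts
non-trivially on $U$ begins with a red letter.

(1) The only shuffle in $U\circ\theta_i$ which produces a violating word is the
diagram $\psi$ that drags the new strand to the far left. It has degree $d$, and
$$(U\circ\theta_i)e=(U\otimes R[x])\,\psi .$$
Sliding a dot or a crossing through $\psi$ produces error terms with fewer
crossings than $\psi$. They involve other shuffles and end in a violating word,
so they vanish in $U\circ\theta_i$. Thus
$(U\circ\theta_i)e\cong\theta_i\boxtimes U\{d\}$. The adjoint map
$\theta_i\circ U\{d\}\to U\circ\theta_i$ has cokernel $F_iU$.

This map commutes with the endomorphism $x$ of $\theta_i$. Its source and target
are free over $R[x]$ of the same finite rank. Its cokernel is finitely generated
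over $R$, and so is killed by a power of $x$. The map is therefore injective.

(2) We claim that $e_\bi T$ has a projective resolution of length at most $n$,
which begins with $e_\bi\tT$ and whose other terms are sums of modules
$e_\bj\tT$ with $\bj$ violating. We may assume that $\bi$ is not violating, and we
induct on its length. Adding a red letter on the right is an exact functor,
which carries such a resolution for $\bi$ to one for $\bi\lambda$. For a black
letter apply (1) to $U=e_\bi T$, so that $F_iU=e_{\bi i}T$, and take the cone of
the resulting map of resolutions. The functor $\theta_i\circ-$ makes every word
violating, so the claim follows. It gives $T\Lot_{\tT}T=T$, which is equivalent
to full faithfulness.

(3) It is enough to work over a field. By (2), $T\Lot_{\tT}\tB$ is a complex of
length at most $n$ of finitely generated free $\Sym$ modules. Its homology has
finite length, because $T$ is finite dimensional. The ring $\Sym$ has depth $n$.
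By the acyclicity lemma \cite{PS}, the homology is concentrated in degree zero,
where it is $\tB/\tT e\tB$.

Consider a matching whose bottom word is violating. Represent it by a minimal
diagram in which the leftmost strand at the bottom makes all of its crossings
above the red crossing. This diagram lies in $\tT e\tB$. So the quotient is
killed by the violating idempotents on both sides, and it equals $\fB$.

(4) A shuffle of two words which begin with red letters begins with a red
letter. So $U\circ U'$ is a $T$ module. Suppose that a shuffle of $\bi$ and $\bi'$
has an initial segment of the same type as $\bi$. This segment cannot contain
the first letter of $\bi'$, since it would then have too many red letters. So
the shuffle is trivial.
\end{proof}

\subsection{Proof of Proposition \ref{admprop}}\label{admproof}

\begin{proof}
Let $\lambda$ be minuscule, write $L=L_\lambda$ and work over a field. The
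calculation which follows recovers the shape of Webster's standard resolution
of $L$ in \cite[\S7]{W1}.

For each weight $\mu$ of the representation $\lambda$, the algebra $T^\lambda$
has one indecomposable projective $P_\mu$ of weight $\mu$, and $\End(P_\mu)=k$.
We normalize it to be self-dual, so that $F_iP_\mu=P_{\mu-\alpha_i}$ when
$\mu^i=1$. Define $P'_\mu$ in the same way for $\lambda^*$. The standard modules
of weight zero are
$$\Delta_\mu=P_\mu\circ P'_{-\mu}.$$

For the lowest weight $\mu=-\lambda^*$, the module $\Delta_\mu$ is projective
with endomorphism ring $k$. The projective module of any word ending in a red
letter is a sum of shifts of it. So $\RHom(\Delta_\mu,L)=k$. Normalize $L$ so that
this lies in bidegree $(0,0)$. Then $L^\star\cong L$.

The module $L$ is killed by every word which begins or ends with a black letter.
By adjunction, $\RHom_{\tT}(-,L)$ vanishes on all modules $\theta_i\circ U$ and
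$U\circ\theta_i$. Suppose that $\mu^i=1$. Apply Proposition \ref{resprop}(1)
first to $P'_{\alpha_i-\mu}$, for which $d=d_i$, and then to $P_\mu$. This gives
\begin{align*}
\RHom(\Delta_\mu,L)&\cong\RHom(P_\mu\circ\theta_i\circ P'_{\alpha_i-\mu}\{d_i\},L)[-1]\\
&\cong\RHom(\Delta_{\mu-\alpha_i}\{d_i\},L)[-1].
\end{align*}
By induction $\RHom(\Delta_\mu,L)$ is one dimensional, of bidegree
$(m_\mu,-s_\mu)$ with $s_\mu\geq m_\mu$.

Since $T$ is quasi-hereditary, $\RHom(L,L)$ has a finite filtration with layers
$$\RHom(L,\Delta_\mu^\star)\otimes\RHom(\Delta_\mu,L)\cong
\RHom(\Delta_\mu,L)^{\otimes2}.$$
Their total degrees are $2(m_\mu-s_\mu)\leq0$. This is the first condition for
admissibility. The global dimension of $T$ is bounded in terms of the number of
weights, independently of $k$. So the lattice $L$ has a finite projective
resolution over $\ZZ$, which gives the second.

Now let $\g$ be simply laced and let $\lambda$ be arbitrary. Over $\QQ$, the
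decomposition theorem shows that $\tT$ is the $\Ext$ algebra of a sum of shifted
simple equivariant perverse sheaves \cite{W2}. So $\tT$, and hence $T$, is graded
Morita equivalent to a non-negatively graded algebra which is semisimple in
degree zero.

The algebra $T$ has finite rank. For some $R=\ZZ[1/N]$ it is therefore graded
Morita equivalent over $R$ to a non-negatively graded algebra $E$, free over
$R$, with $E_0$ separable. Under this equivalence $L$ is concentrated in a single
degree, which we take to be zero. The bar resolution relative to $E_0$ has
$i$th term
$$L\otimes_{E_0}(E_{>0})^{\otimes_{E_0}i}\otimes_{E_0}E .$$
This is projective and generated in degrees at least $i$, over $R$ and in every
fiber. Both conditions follow.
\end{proof}

\begin{thebibliography}{DGLM}

\bibitem[BC]{BC} A. Beliakova and B. Cooper, \emph{Steenrod structures on
categorified quantum groups}, Fund. Math. 241 (2018).

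\bibitem[Bir]{Bir} J. Birman, \emph{On the stable equivalence of plat
representations of knots and links}, Canad. J. Math. 28 (1976).

\bibitem[BHS]{BHS} R. Burklund, J. Hahn and A. Senger, \emph{Galois
reconstruction of Artin--Tate $\mathbb R$-motivic spectra}, arXiv:2010.10325.

\bibitem[DR]{DR} V. Dlab and C. M. Ringel, \emph{Indecomposable representations
of graphs and algebras}, Mem. Amer. Math. Soc. 6 (1976), no. 173.

\bibitem[DGLM]{DGLM} A. Dranowski, M. Guo, A. Lauda and A. Manion,
\emph{Spectral 2-actions, foams, and frames in the spectrification of Khovanov
arc algebras}, arXiv:2402.11368.

\bibitem[GIKR]{GIKR} B. Gheorghe, D. Isaksen, A. Krause and N. Ricka,
\emph{$\CC$-motivic modular forms}, J. Eur. Math. Soc. 24 (2022).

\bibitem[GL]{GL} J. Grlj and A. Lauda, \emph{Action of the Witt algebra on
categorified quantum groups}, arXiv:2507.01877.

\bibitem[GR]{GR} A. Gu\'erin and F. Roz, \emph{Symmetries of colored
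Khovanov--Rozansky homology}, arXiv:2610.13210.

\bibitem[HKK]{HKK} P. Hu, D. Kriz and I. Kriz, \emph{Field theories, stable
homotopy theory and Khovanov homology}, Topology Proc. 48 (2016).

\bibitem[HKS]{HKS} P. Hu, I. Kriz and P. Somberg, \emph{Derived representation
theory of Lie algebras and stable homotopy categorification of $sl_k$},
arXiv:1810.10503.

\bibitem[JLS]{JLS} D. Jones, A. Lobb and D. Sch\"utz, \emph{An
$\mathfrak{sl}_n$ stable homotopy type for matched diagrams}, arXiv:1506.07725.

\bibitem[KK]{KK} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest
weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190
(2012).

\bibitem[KL]{KL} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to
categorification of quantum groups I}, Represent. Theory 13 (2009).

\bibitem[KR]{KR} M. Khovanov and L. Rozansky, \emph{Positive half of the Witt
algebra acts on triply graded link homology}, Quantum Topol. 7 (2016).

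\bibitem[Kit]{Kit} N. Kitchloo, \emph{Symmetry breaking and link homologies
I, II, III}, arXiv:1910.07443, 1910.07444, 1910.07516.

\bibitem[LLS]{LLS} T. Lawson, R. Lipshitz and S. Sarkar, \emph{Khovanov homotopy
type, Burnside category and products}, Geom. Topol. 24 (2020).

\bibitem[LS]{LS} R. Lipshitz and S. Sarkar, \emph{A Khovanov stable homotopy
type}, J. Amer. Math. Soc. 27 (2014).

\bibitem[LOS]{LOS} A. Lobb, P. Orson and D. Sch\"utz, \emph{A Khovanov stable
homotopy type for colored links}, arXiv:1602.01386.

\bibitem[Lur]{SAG} J. Lurie, \emph{Spectral Algebraic Geometry}, 2018.

\bibitem[Lus]{Lus} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized
enveloping algebras}, J. Amer. Math. Soc. 4 (1991).

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IH\'ES 42 (1973).

\bibitem[PVdB]{PVdB} A. Polishchuk and M. Van den Bergh, \emph{Semiorthogonal
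decompositions of the categories of equivariant coherent sheaves for some
reflection groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Pst]{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular
motivic category}, Invent. Math. 232 (2023).

\bibitem[Rou]{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and
KLR-algebras}, J. Reine Angew. Math. 659 (2011).

\bibitem[Voe]{Voe} V. Voevodsky, \emph{Reduced power operations in motivic
cohomology}, Publ. Math. IH\'ES 98 (2003).

\bibitem[Vol]{Vol} M. Volpe, \emph{The six operations in topology},
arXiv:2110.10212.

\bibitem[We1]{W1} B. Webster, \emph{Knot invariants and higher representation
theory}, Mem. Amer. Math. Soc. 250 (2017), arXiv:1309.3796.

\bibitem[We2]{W2} B. Webster, \emph{Weighted Khovanov--Lauda--Rouquier
algebras}, arXiv:1209.2463.

\bibitem[We3]{W3} B. Webster, \emph{Tensor product algebras, Grassmannians and
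Khovanov homology}, arXiv:1312.7357.

\end{thebibliography}

\end{document}
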